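# A regulator for II₁ factors: K₂, homology of unitary groups, and vanishing of L²-homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We define a regulator for II₁ factors, analogous to Bunke's regulator form for algebras of smooth functions. It shows that the Schur multiplier of the unitary group of a free group factor, and the algebraic $K_2$ of the factor, have rank $2^{\aleph_0}$. So the de la Harpe–McDuff acyclicity theorem fails for II₁ factors, although we show that it holds for $R^\omega$. The regulator of a separable factor is nonzero exactly when its first Connes–Shlyakhtenko $L^2$-Betti number is nonzero. We also prove that all these Betti numbers vanish for the hyperfinite factor $R$ and for every McDuff factor.

## 1. Introduction

Groups are discrete, $K_n$ denotes algebraic $K$-theory, and derivations are not assumed continuous.

### Previous results

**Unitary groups.** De la Harpe and McDuff [HM] proved in 1983 that the unitary group $U(M)$ of a properly infinite von Neumann algebra is acyclic. The case of a II₁ factor was left open. In that case $H_1(U(M))=0$ by Broise [Br], and $K_1(M)\cong\mathbb R$ by Fack–de la Harpe [FH] and Lück–Rørdam [LR].

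De la Harpe and McDuff asked whether the universal cover of $U(M)$ in the norm topology is perfect. That would give $H_2(U(M))\ne0$, but Sarkowicz [Sa] showed in 2024 that the cover splits. To my knowledge, the vanishing of $H_2(U(M))$ or of $K_2(M)$ had not been decided for any II₁ factor.

**$L^2$-homology.** Connes and Shlyakhtenko [CS] introduced $L^2$-Betti numbers $\beta_n^{(2)}(M)$ of tracial von Neumann algebras in 2003. The best results so far are these.

- All $\beta_n^{(2)}$ vanish if the centre is diffuse (Thom [Th], extending [CS]).
- The continuous variant of $\beta_1^{(2)}$ always vanishes (Popa–Vaes [PV]).
- For a separable II₁ factor, $\beta_1^{(2)}\in\{0,\infty\}$, and the value is $\infty$ for free group factors (Huang–Kudaybergenov–Sukochev–Yan [HKSY], November 2026).

To my knowledge, $\beta_n^{(2)}(R)$ was unknown for every $n\ge1$, and no separable II₁ factor was known to have $\beta_1^{(2)}=0$.

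### New results

Section 3 defines a regulator on $K_2(M)$.

**Theorem A.** *Let $M$ be a II₁ factor with separable predual. The regulator is nonzero if and only if $\beta_1^{(2)}(M)\neq0$. In that case:*

1. *the image of $H_2(U(M);\mathbb Z)\to K_2(M)$ has torsion-free rank $2^{\aleph_0}$;*
2. *$\dim_{\mathbb Q}H_{2k}(U(M);\mathbb Q)=2^{\aleph_0}$ for every $k\geq1$.*

*This applies to $L(\mathbb F_n)$ for $2\le n<\infty$, and to every II₁ factor with a finite generating tuple of free entropy dimension $\delta_0>1$.*

**Theorem B.** *Let $M=N\bar\otimes R$, where $N$ is any tracial von Neumann algebra. Then*
$$\beta_n^{(2)}(M)=0\qquad\text{for all }n\ge0 .$$
*In particular, every derivation $M\to\operatorname{Aff}(M\bar\otimes M^{op})$ is inner.*

This gives the von Neumann algebra version of the Cheeger–Gromov theorem [CG].

**Corollary C.** *All $L^2$-Betti numbers of a diffuse injective tracial von Neumann algebra with separable predual vanish. In particular, $\beta^{(2)}_n(L\Gamma)=0$ for every countably infinite amenable group $\Gamma$ and every $n$.*

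Finally, acyclicity of $U(M)$ depends on the factor.

**Proposition D.** *For every free ultrafilter $\omega$ on $\mathbb N$, the group $U(R^\omega)$ is acyclic.*

We do not decide whether $K_2(R)$ or $H_2(U(R))$ vanishes.

### Method

Bunke [Bu] maps the $K$-theory of $C^\infty(X)$ to differential forms, using the Goodwillie–Jones Chern character followed by $a_0\otimes\dots\otimes a_n\mapsto \frac1{n!}a_0\,da_1\cdots da_n$. He studies classes through smooth deformations to zero, and controls the resulting forms by a dimension count.

We follow him in mapping $K$-theory to forms, replacing vector fields by derivations into $\operatorname{Aff}(M\bar\otimes M^{op})$, and we measure the values by von Neumann dimension. Along a deformation to the identity we find a 2-chain whose regulator has arbitrarily large rank. Closing the chain to a cycle changes the regulator by bounded rank, so the cycle is nontrivial.

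Theorem B loosely resembles Bunke's vanishing of forms for dimension reasons. Its proof rests on the commutator decomposition in Section 5.

## 2. Conventions and quoted results

Write $\operatorname{Aff}(M)$ for the algebra of affiliated operators, and put $\mathcal E=\operatorname{Aff}(M\bar\otimes M^{op})$. All normalized traces are denoted by $\tau$.

For an algebra $B$, let $B^e=B\otimes B^{op}$ be the algebraic tensor product. We identify $B$-bimodules with left $B^e$-modules. Thus $\mathcal E$ is an $M$-bimodule with $a\cdot\xi\cdot b=(a\otimes b^{op})\xi$. The derivations $M\to\mathcal E$ form a right $\mathcal E$-module $\operatorname{Der}$. By [Th, §3],
$$\beta_n^{(2)}(M)=\dim_{\mathcal E}\operatorname{Tor}^{M^e}_n(\mathcal E,M).$$

We use the following facts.

**(F1)** [Lü, Chapters 6 and 8]. A tracial von Neumann algebra is semihereditary. Its algebra of affiliated operators is von Neumann regular and is a two-sided Ore localization of it. Dimension is additive in short exact sequences, and the dimension of a module is the supremum over its finitely generated submodules.

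**(F2)** The rank $\operatorname{rk}Z$ of a matrix of affiliated operators is the unnormalized trace of its range projection. It equals the dimension of the column module and of the row module. Rank is subadditive and does not increase under multiplication. For $\xi,\eta\in\mathcal E$ we have $\operatorname{rk}(\xi\eta)\ge\operatorname{rk}\xi+\operatorname{rk}\eta-1$. Rank is lower semicontinuous for convergence in measure [FK, Lemma 3.4].

**(F3)** [Th, §3]. For a $*$-subalgebra $D\subset M$, the Hochschild cohomology $H^n(D,\mathcal E)$ is the $\mathcal E$-dual of $\operatorname{Tor}^{D^e}_n(\mathcal E,D)$. It has the same dimension, and it vanishes if that dimension is zero.

**(F4)** [HKSY, Corollary 1.2, Theorem 5.1, Proposition 6.1]. A II₁ factor with separable predual has $\beta_1^{(2)}\in\{0,\infty\}$. The value is $\infty$ for the examples listed in Theorem A.

**(F5)** [Br], [DT, Corollary 3.2]. Every unitary in a II₁ factor is a product of 32 symmetries of trace zero. Any two such symmetries are conjugate, so every unitary is a product of 16 commutators of unitaries.

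**(F6)** [Po, Corollary 4.1]. A II₁ factor $M$ with separable predual contains a hyperfinite subfactor $R$ with $R'\cap M=\mathbb C$.

Theorem B uses only (F1)–(F3).

## 3. The regulator

Let $\xi\mapsto\xi^T$ be the linear anti-automorphism of $\mathcal E$ determined by $(a\otimes b^{op})^T=b\otimes a^{op}$. It preserves rank. Put $\langle\xi,\eta\rangle=\xi^T\eta$. Then
$$\langle a\cdot\xi\cdot b,\eta\rangle=\langle\xi,b\cdot\eta\cdot a\rangle .\tag{1}$$
For matrices over $\mathcal E$ put $\langle\xi,\eta\rangle=\sum_{i,j}\langle\xi_{ij},\eta_{ji}\rangle$. Then (1) also holds for matrices $a,b$ over $M$.

Let $\delta,\delta'\in\operatorname{Der}$ act entrywise on matrices. For $g,h\in GL(M)=\bigcup_n GL_n(M)$, define
$$l(g)=g^{-1}\cdot\delta(g),\qquad r(h)=\delta'(h)\cdot h^{-1},\qquad \rho_{\delta,\delta'}(g,h)=\langle l(g),r(h)\rangle\in\mathcal E .$$
This is the Dennis trace $[g|h]\mapsto (gh)^{-1}\otimes g\otimes h$, followed by $a_0\otimes a_1\otimes a_2\mapsto\langle a_0\cdot\delta a_1,\delta'a_2\rangle$. It is the analogue of Bunke's degree-two regulator form, evaluated on two vector fields.

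**Lemma 3.1.** *The function $\rho=\rho_{\delta,\delta'}$ is a normalized 2-cocycle with trivial action on $\mathcal E$. It is a coboundary if $\delta'$ is inner.*

*Proof.* The Leibniz rule gives
$$l(gh)=h^{-1}\cdot l(g)\cdot h+l(h),\qquad r(hk)=r(h)+h\cdot r(k)\cdot h^{-1}.$$
Together with (1), this gives $\rho(g,h)+\rho(gh,k)=\rho(h,k)+\rho(g,hk)$.

If $\delta'(a)=a\cdot\xi-\xi\cdot a$, regard $\xi$ as a scalar diagonal matrix. Then $r(h)=h\cdot\xi\cdot h^{-1}-\xi$, and hence $\rho(g,h)=\langle l(gh)-l(g)-l(h),\xi\rangle$. ∎

Recall that $K_2(M)=H_2([GL(M),GL(M)];\mathbb Z)$. The **regulator** of $z\in K_2(M)$ is the bilinear map $(\delta,\delta')\mapsto\rho_{\delta,\delta'}(z)$. For a II₁ factor, $U(M)$ is perfect by (F5), so there is a natural map $H_2(U(M);\mathbb Z)\to K_2(M)$.

## 4. Proof of Theorem A

If $\beta_1^{(2)}(M)=0$, the regulator vanishes by (F3) and Lemma 3.1. Otherwise $\beta_1^{(2)}(M)=\infty$ by (F4), so $\dim\operatorname{Der}=\infty$. We assume this for the rest of the section.

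**Lemma 4.1.** *For every finite $S\subset M$ there are $\delta\in\operatorname{Der}$ and $x\in M$ with $\delta(S)=0$ and $\operatorname{rk}\delta(x)>3/4$.*

*Proof.* **Step 1: a matrix of large rank.** Choose $\delta^1,\dots,\delta^s$ generating a submodule of dimension greater than $|S|+4$. For finite $F\subset M$, the kernel of the matrix $(\delta^a(z))_{z\in F,\,a\le s}$ has the form $e_F\mathcal E^s$ for a projection $e_F$. These projections decrease as $F$ grows, and the kernel of $\mathcal E^s\to\operatorname{Der}$ is $(\bigwedge_F e_F)\mathcal E^s$. By normality of the trace, the matrix has rank greater than $|S|+4$ for some $F=\{z_1,\dots,z_K\}$. We may assume that this list begins with $S$.

Take $R\subset M$ as in (F6), and let $R_0\subset R$ be a weakly dense increasing union of matrix algebras. Hochschild homology commutes with directed unions, so $\operatorname{Tor}_1^{R_0^e}(\mathcal E,R_0)=0$. By (F3), each $\delta^a$ is inner on $R_0$.

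As in [PV], we subtract these inner derivations. This changes the matrix by a column times a row, which has rank at most one. So we may assume that $\delta^a(R_0)=0$ for all $a$, and that the rank exceeds $|S|+3$.

**Step 2: triangular form.** Let $D_j$ be the module of derivations in $\sum_a\delta^a\mathcal E$ that kill $z_1,\dots,z_{j-1}$. It is finitely generated because $\mathcal E$ is regular. Hence $\{\delta(z_j):\delta\in D_j\}=f_j\mathcal E$ for a projection $f_j$. By additivity of dimension, $\sum_j\tau(f_j)$ is the rank of the matrix.

Choose $\delta_j\in D_j$ with $\delta_j(z_j)=f_j$. From now on use only the indices $j>|S|$. Then $\delta_j(S)=0$ and $\sum_j\tau(f_j)>3$.

**Step 3: spreading the ranges.** The unitaries $w=u\otimes v^{op}$, with $u,v\in U(R_0)$, form a group with trivial relative commutant in $M\bar\otimes M^{op}$. So for a projection $f$, the element of least $2$-norm in the closed convex hull of $\{wfw^*\}$ is the scalar $\tau(f)$. Given another projection $e$, we can therefore choose $w$ with
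$$\tau(e\vee wfw^*)-\tau(e)\ \ge\ \tau\big((1-e)wfw^*\big)\ \ge\ \tfrac12\tau(1-e)\tau(f).$$
Choosing $w_j=u_j\otimes v_j^{op}$ successively in this way, we obtain
$$\tau\Big(1-\bigvee_j w_jf_jw_j^*\Big)\le\prod_j\big(1-\tfrac12\tau(f_j)\big)\le\exp(-3/2)<\tfrac14 .$$

Put $x_\varepsilon=\sum_j\varepsilon^ju_jz_jv_j$. Then $\delta_j(x_\varepsilon)=\sum_{i\ge j}\varepsilon^iw_i\delta_j(z_i)$, so $\varepsilon^{-j}\delta_j(x_\varepsilon)\to w_jf_j$ in measure as $\varepsilon\to0$. By (F2), the row $(\delta_j(x_\varepsilon))_j$ has rank greater than $3/4$ for small $\varepsilon>0$. Its range projection equals $\sum_j\delta_j(x_\varepsilon)\xi_j$ for some $\xi_j\in\mathcal E$. Take $\delta=\sum_j\delta_j\xi_j$ and $x=x_\varepsilon$. ∎

**Lemma 4.2.** *There are derivations $\delta_a,\delta'_a$ $(1\le a\le m)$ and self-adjoint elements $x_j,y_j\in M$ $(1\le j\le s)$ such that the matrix*
$$\Phi_{ab}=\sum_{j}\Big(\langle\delta_ax_j,\delta_b'y_j\rangle-\langle\delta_ay_j,\delta_b'x_j\rangle\Big)\tag{2}$$
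*has rank greater than $128$.*

*Proof.* Let $m=512$. Use Lemma 4.1 to choose pairs
$$(\delta_1,x_1),\ (\delta_1',y_1),\ \dots,\ (\delta_m,x_m),\ (\delta_m',y_m)$$
in this order. Each derivation is chosen to kill all earlier elements, and to have rank greater than $3/4$ on its own element.

Let $\Phi^\varepsilon$ be the matrix (2) with $x_j$ replaced by $\varepsilon^{2j}x_j$. Only indices $j\ge\max(a,b)$ contribute to $\Phi^\varepsilon_{ab}$, and $\delta_a'x_a=0$. So $(\varepsilon^{-a-b}\Phi^\varepsilon_{ab})$ converges to the diagonal matrix with entries $\langle\delta_ax_a,\delta_a'y_a\rangle$. Each of these has rank greater than $1/2$. Hence $\operatorname{rk}\Phi^\varepsilon>256$ for small $\varepsilon>0$.

Split all the elements into real and imaginary parts. This writes $\Phi^\varepsilon=\Phi_1+i\Phi_2$, where $\Phi_1$ and $\Phi_2$ have the form (2) with self-adjoint elements. One of them has rank greater than $128$. ∎

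**Proof of part 1.** Fix the data of Lemma 4.2 and consider the $M_m(\mathcal E)$-valued cocycle $\rho=(\rho_{\delta_a,\delta_b'})_{a,b}$. For $g,h\in U(M)$, the matrix $\rho(g,h)$ is a column times a row. Thus
$$\operatorname{rk}\rho(g,h)\le1.\tag{3}$$

For a finite list of pairs of unitaries $(g_j,h_j)$, put $k_j=g_jh_jg_j^{-1}h_j^{-1}$. Consider the following chain in the normalized bar complex:
$$\sum_j\Big([g_j|h_j]-[h_j|g_j]-[k_j|h_jg_j]+[k_1\cdots k_{j-1}|k_j]\Big).\tag{4}$$
Since $\partial[g|h]=[g]+[h]-[gh]$, its boundary is $-[\prod_j k_j]$. The value of $\rho$ on such a chain is a version of Goldman's symplectic form [Go].

For self-adjoint $x$ and real $t$, let $c_t(x)=(1+itx/2)(1-itx/2)^{-1}\in U(M)$. Let $\Theta(t)$ be the value of $\rho$ on the chain (4) for the $s$ pairs $(c_t(x_j),c_t(y_j))$.

By (F5), we can append 16 further pairs so that the product of all the commutators is $1$. No regularity in $t$ is required of this choice. We obtain a class $z_t\in H_2(U(M);\mathbb Z)$. The extra pairs add 64 terms to (4), so (3) gives
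$$\operatorname{rk}\big(\rho(z_t)-\Theta(t)\big)\le64.\tag{5}$$

Next we expand $\Theta$. Call an $\mathcal E$-valued function *analytic* if it is a finite sum of terms $\xi a(t)\eta$, where $\xi,\eta\in\mathcal E$ are fixed and $a:\mathbb R\to M\bar\otimes M^{op}$ is norm-analytic. Such a function is differentiable in measure, with analytic derivative. Write $O(t^k)$ for $t^k$ times an analytic function.

For every derivation $\delta$,
$$\delta(c_t(x))=it\,(1-itx/2)^{-1}\cdot\delta(x)\cdot(1-itx/2)^{-1}.$$
Let $v(t)=1+it\dot v+\cdots$ and $w(t)=1+it\dot w+\cdots$ be words in the $c_t(x_j)^{\pm1}$ and $c_t(y_j)^{\pm1}$. The Leibniz rule gives
$$\rho(v(t),w(t))_{ab}=-t^2\langle\delta_a\dot v,\delta'_b\dot w\rangle+O(t^3).$$
Commutators have $\dot w=0$, so the last two terms in (4) contribute $O(t^3)$. Therefore
$$\Theta(t)=-t^2\Phi+O(t^3),\qquad t^{-1}\Theta'(t)\to-2\Phi\quad(t\to0).$$
By (F2), there is $t_0>0$ such that $\operatorname{rk}\Theta'(t)>128$ for $0<t<t_0$.

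Suppose that $t_n\to t\in(0,t_0)$, with $t_n\neq t$ and $\rho(z_{t_n})=\rho(z_t)$. By (5), the difference quotients $(\Theta(t_n)-\Theta(t))/(t_n-t)$ have rank at most $128$. Then so does their limit $\Theta'(t)$, which is a contradiction.

So the map $t\mapsto\rho(z_t)$ on $(0,t_0)$ has discrete fibres. The fibres are therefore countable, and the map takes $2^{\aleph_0}$ values. These values span a $\mathbb Q$-vector space of dimension $2^{\aleph_0}$. Since evaluation of $\rho$ factors through $K_2(M)$, the regulator is nonzero and the rank in part 1 is at least $2^{\aleph_0}$. It is no larger because $|M|=2^{\aleph_0}$.

**Proof of part 2.** Write $M=M_k(P)$. The compression formula of [CS] gives $\beta_1^{(2)}(P)=k^2\beta_1^{(2)}(M)\ne0$. By part 1, the image $V$ of $H_2(U(P);\mathbb Q)$ in $K_2(P)\otimes\mathbb Q$ has dimension $2^{\aleph_0}$.

Under block sum, $H_*(GL(P);\mathbb Q)$ is the free graded-commutative algebra on $K_{>0}(P)\otimes\mathbb Q$. This is the Milnor–Moore theorem; see [Lo, §11.2]. The block-diagonal inclusions $U(P)^k\subset U(M)\subset GL(P)$ show that the image of $H_{2k}(U(M);\mathbb Q)$ contains $\operatorname{Sym}^kV$. The upper bound again follows from cardinality. ∎

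## 5. A commutator decomposition

The goal of this section is Lemma 5.3. It writes elements of $N\bar\otimes R$, up to small rank, as commutators of elements that have large commutants.

Call a family of operators *jointly nilpotent* if all products of some fixed length vanish. The first lemma combines the Lie algebra form of Fell's absorption principle with a Følner-type truncation.

**Lemma 5.1.** *Let $\varphi_1,\dots,\varphi_m$ be jointly nilpotent operators on a finite-dimensional complex vector space $V$. Let $v_1,\dots,v_m\in V$ and $\varepsilon>0$. Then there exist*

- *a power of two $L$,*
- *jointly nilpotent $g_1,\dots,g_m\in M_L(\mathbb C)$ with $\|g_r\|<\varepsilon$,*
- *a projection $e\in M_L(\mathbb C)$ with $\tau(e)<\varepsilon$,*
- *an element $b\in V\otimes M_L(\mathbb C)$,*

*such that, for all $r$,*
$$\big((\varphi_r\otimes\mathrm{id}+\mathrm{id}\otimes\operatorname{ad}g_r)(b)-v_r\otimes1\big)(1-e)=0 .$$

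*Proof.* Define operators $X_r$ on $\widetilde V=V\oplus\mathbb Cv_0$ by $X_r|_V=\varphi_r$ and $X_rv_0=-v_r$. They are jointly nilpotent. So they define a representation of a free nilpotent Lie algebra $\mathfrak n$, of sufficiently large class, on generators $X_1,\dots,X_m$.

Grade its enveloping algebra $H=\bigoplus_jH_j$ by $\deg X_r=1$. In the tensor product representation $\widetilde V\otimes H$, write
$$h(v_0\otimes1)=v_0\otimes h+\beta(h),\qquad\beta(h)\in V\otimes H.$$
This is possible because $\mathfrak n$ acts trivially on $\widetilde V/V$. Applying $X_r$ to both sides gives
$$(\varphi_r\otimes1+1\otimes X_r)\beta(h)-\beta(X_rh)=v_r\otimes h.\tag{6}$$

By the Poincaré–Birkhoff–Witt theorem, $\dim H_{\le D}$ grows polynomially in $D$. Hence there is $D$ with $\dim H_D<\frac\varepsilon2\dim H_{\le D}$.

Let $W=H/H_{>D}$, identified as a vector space with $H_{\le D}$. Let $g_r$ be left multiplication by $X_r$ on $W$. These operators raise degree, so they are jointly nilpotent. Choose an inner product for which the $H_j$ are orthogonal. Multiplying the norm on $H_j$ by $\lambda^j$ multiplies $\|g_r\|$ by $\lambda$, so we can arrange $\|g_r\|<\varepsilon$.

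Define $b\in\operatorname{Hom}(W,V\otimes W)=V\otimes\operatorname{End}(W)$ by sending $h\in H_{\le D}$ to the class of $\beta(h)$. By (6),
$$(\varphi_r\otimes1+1\otimes g_r)\circ b-b\circ g_r=v_r\otimes1\qquad\text{on }H_{<D}.$$
This is the required identity, with $e$ the projection onto $H_D$.

Finally, take a large power of two $L$ and write $\mathbb C^L=W^{\oplus a}\oplus\mathbb C^s$ with $s<\dim W$. Use the data above on each copy of $W$. On $\mathbb C^s$ put $g_r=0$, $b=0$ and $e=1$. Then $\tau(e)<\varepsilon$ once $L$ is large enough. ∎

Write $R=\bar\bigotimes_{i\in\mathbb N}M_2(\mathbb C)$. For $J\subset\mathbb N$, let $R_J$ be the subfactor generated by the tensor positions in $J$.

A *Pauli word* is an elementary tensor whose letters are Pauli matrices or $1$, with all but finitely many letters equal to $1$. The Pauli words $P_1,P_2,\dots$ are self-adjoint unitaries and form an orthonormal basis of $L^2(R)$.

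Let $Q=R_{\rm odd}$ and $T=R_{\rm even}$, so that $R=Q\bar\otimes T$.

**Lemma 5.2.** *For every $\eta>0$ there are $c\in R$, a projection $p\in R$ with $\tau(p)<\eta$, and elements $b_k\in T$ such that*
$$(1-p)P_k=(1-p)[c,b_k]\qquad\text{for all }k.$$

*Proof.* List the Pauli words of $Q$ as $q_1,q_2,\dots$. Write $P_k=q_{r(k)}y_k$, with $y_k$ a Pauli word of $T$. Let $T_n$ be the product of the first $n$ tensor factors of $T$.

We construct increasing integers $n_k$ and jointly nilpotent families $(f_r^{(k)})_{r\ge1}$ in $T_{n_k}$, each with finitely many nonzero members. Start with $n_0=0$ and $f_r^{(0)}=0$.

At step $k$, choose $n\ge n_{k-1}$ with $y_k\in T_n$. Choose $m\ge r(k)$ such that $f_r^{(k-1)}=0$ for $r>m$. Apply Lemma 5.1 with
$$V=T_n,\qquad\varphi_r=\operatorname{ad}f^{(k-1)}_r,\qquad\varepsilon=\eta2^{-k}/m,$$
taking $v_{r(k)}=y_k$ and all other $v_r=0$. The operators $\varphi_r$ are jointly nilpotent because the $f_r^{(k-1)}$ are.

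Identify the resulting $M_L(\mathbb C)$ with the next tensor factors of $T$, so that $T_n\otimes M_L(\mathbb C)=T_{n_k}$. Denote the output by $g_r^{(k)}$, $e_k$ and $b_k$, and put $g_r^{(k)}=0$ for $r>m$. Set
$$f_r^{(k)}=f_r^{(k-1)}+g_r^{(k)}.$$
The two families on the right commute with each other, so the new family is again jointly nilpotent.

The series $c=\sum_{k}\sum_rq_rg_r^{(k)}$ converges in norm. The element $b_k$ commutes with $Q$ and with $g_r^{(k')}$ for all $k'>k$. Hence $[c,b_k]=\sum_rq_r[f_r^{(k)},b_k]$, and Lemma 5.1 gives
$$([c,b_k]-P_k)(1-e_k)=0.$$
So the range projection of $[c,b_k]-P_k$ has trace less than $\eta2^{-k}$. Let $p$ be the supremum of these range projections. ∎

From now on let $M=N\bar\otimes R$. We work in the algebra
$$A=\bigcap_{1\le s<\infty}L^s(M),\qquad M\subset A\subset\operatorname{Aff}(M).$$

**Lemma 5.3.** *Let $J\subset\mathbb N$ be infinite, and let $B\subset M$ be a unital subalgebra commuting with $R_J$. Let $X\subset A$ be a finitely generated $B$-sub-bimodule, and let $\eta>0$. Then there exist*

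- *$c\in R_J$ and a projection $p\in R_J$ with $\tau(p)<\eta$,*
- *an infinite set $J'\subset J$,*
- *a $B$-bimodule map $\sigma:X\to A$ whose values commute with $R_{J'}$,*

*such that*
$$x=px+(1-p)c\,\sigma(x)-(1-p)\sigma(x)\,c\qquad\text{for all }x\in X.\tag{7}$$

*Proof.* Take $c,p,b_k$ from Lemma 5.2. Let $K_l$ be the finite set of indices $k$ for which the last non-identity letter of $P_k$ is in position $l$. Let $F$ be a finite generating set of $X$.

Let $E_j$ be the conditional expectation onto $N\bar\otimes R_{\{1,\dots,j-1\}}$. For $x\in A$ we have $E_jx\to x$ in every $L^s$ with $s<\infty$. So we can choose $j_1<j_2<\cdots$ in $J$ with
$$\|x-E_{j_l}x\|_l\sum_{k\in K_l}\|b_k\|\le2^{-l}\qquad(x\in F).\tag{8}$$

Put $J_0=\{j_1,j_2,\dots\}$ and $J'=\{j_1,j_3,j_5,\dots\}$. Transport $c,p,b_k,P_k$ to $R_{J_0}$ by moving position $l$ to position $j_l$, and keep the same names. Each $b_k$ now commutes with $R_{J'}$.

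Write $M=M_0\bar\otimes R_{J_0}$, where $M_0=N\bar\otimes R_{\mathbb N\setminus J_0}$ contains $B$. Every $x\in A$ has an $L^2$-convergent expansion
$$x=\sum_kx_kP_k,\qquad x_k=E_{M_0}(xP_k).$$
The maps $x\mapsto x_k$ are $B$-bimodule maps.

For $k\in K_l$, the word $P_k$ has a traceless letter in position $j_l$, so $E_{M_0}(E_{j_l}(x)P_k)=0$. Hence $\|x_k\|_s\le\|x-E_{j_l}x\|_s$. By (8), the series
$$\sigma(x)=\sum_kx_kb_k$$
converges absolutely in every $L^s$ for $x\in F$, and therefore for all $x\in X$. It defines a $B$-bimodule map $X\to A$ whose values commute with $R_{J'}$.

The coefficients $x_k$ commute with $c$ and $p$. Therefore
$$(1-p)[c,\sigma(x)]=\sum_kx_k(1-p)[c,b_k]=\sum_kx_k(1-p)P_k=(1-p)x,$$
which is (7). ∎

## 6. Proof of Theorem B

Like Thom's proof for algebras with diffuse centre [Th, §2], the argument uses a relative bar resolution. Lemma 5.3 takes the place of the centre.

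Partition $\mathbb N$ into infinite sets $I_1,I_2,\dots$. Put
$$B_k=R_{I_1\cup\dots\cup I_k},\qquad\mathcal B=\bigcup_kB_k,\qquad Y_n=\underbrace{A\otimes_{\mathcal B}\cdots\otimes_{\mathcal B}A}_{n\text{ factors}},$$
with $Y_0=\mathcal B$.

**Lemma 6.1.** *Let $B=B_k$ and $J=I_{k+1}$. Let $X\subset A$ be a finitely generated $B$-sub-bimodule, and put $Y=X^{\otimes_Bn}$, with $Y=B$ if $n=0$. For every $\eta>0$, the natural map $\iota:Y\to Y_n$ can be written as*
$$\iota=\sum_iu_i\theta_i$$
*with fewer than $2^{n+1}$ terms. Here each $\theta_i:Y\to Y_n$ is a $B$-bimodule map, and each $u_i\in R_J^e$ has rank less than $\eta$ in $\mathcal E$.*

*Proof.* Call a map *small* if it has the form $u\theta$, with $u$ and $\theta$ as in the statement.

Put $J_0=J$ and $c_0=1$. For $j=1,\dots,n$, apply Lemma 5.3 to the set $J_{j-1}$ and the bimodule $X+c_{j-1}X$. This is a finitely generated $B$-bimodule because $c_{j-1}$ commutes with $B$. We obtain $c_j,p_j\in R_{J_{j-1}}$, an infinite set $J_j\subset J_{j-1}$, and a map $\sigma_j$ whose values commute with $R_{J_j}$.

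We claim that, for $0\le j\le n$, the map $\iota$ is a sum of $2^j-1$ small maps and $2^j$ maps of the form
$$x_1\otimes\dots\otimes x_n\mapsto a\,\sigma_1(d_0x_1)\otimes\dots\otimes\sigma_j(d_{j-1}x_j)\,d_j\otimes x_{j+1}\otimes\dots\otimes x_n,\tag{9}$$
where $a\in R_J$ and $d_i\in\{1,c_i\}$.

For $j=0$ this is clear. Suppose it holds for some $j<n$. In (9), move $d_j\in\mathcal B$ across the tensor sign. Then expand $x=d_jx_{j+1}$ by (7), using $c_{j+1}$, $p_{j+1}$ and $\sigma_{j+1}$.

The three resulting terms have left coefficients $p_{j+1}$, $(1-p_{j+1})c_{j+1}$ and $-(1-p_{j+1})$. These lie in $R_{J_j}\subset\mathcal B$, so they commute with the values of $\sigma_1,\dots,\sigma_j$ and can be moved to the far left. The first term is then small, with $u=ap_{j+1}\otimes1$. The other two have the form (9) for $j+1$. All these maps are well defined on $Y$, because the operation in each slot is a $B$-bimodule map. This proves the claim.

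For $j=n$, each map (9) equals $(a\otimes d_n^{op})\theta$, where
$$\theta(x_1\otimes\dots\otimes x_n)=\sigma_1(d_0x_1)\otimes\dots\otimes\sigma_n(d_{n-1}x_n).$$
If $n=0$, take $\theta=\iota$. In either case the values of $\theta$ commute with $R_{J_n}$.

Choose projections $e_1,\dots,e_L\in R_{J_n}$ with sum $1$ and traces less than $\eta$. The projection $u=\sum_ie_i\otimes e_i^{op}$ has rank $\sum_i\tau(e_i)^2<\eta$ and satisfies $u\theta=\theta$. So these $2^n$ maps are also small. ∎

**Lemma 6.2.** *For all $n,q\ge0$, we have $\dim\operatorname{Tor}_q^{\mathcal B^e}(\mathcal E,Y_n)=0$.*

*Proof.* Compute Tor by the bar complexes
$$C_q(B,Y)=\mathcal E\otimes(B^e)^{\otimes q}\otimes Y.$$
The complex $C_*(\mathcal B,Y_n)$ is the directed colimit of the complexes $C_*(B,Y)$, with $B$ and $Y$ as in Lemma 6.1. So every homology class has the form $[\iota_*z]$ for a cycle
$$z=\sum_{j=1}^m\xi_j\otimes w_j\in C_q(B,Y),\qquad\xi_j\in\mathcal E .$$

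Let $u\in R_J^e$, and let $\theta:Y\to Y_n$ be a $B$-bimodule map. Since $u$ commutes with $B^e$, the chain $zu=\sum_j\xi_ju\otimes w_j$ is a cycle. The cycles $\theta_*(zu)$ and $(u\theta)_*z$ are homologous in $C_*(\mathcal B,Y_n)$, by the standard homotopy
$$\xi\otimes a_1\otimes\dots\otimes a_q\otimes y\ \longmapsto\ \sum_{i=0}^q(-1)^i\,\xi\otimes a_1\otimes\dots\otimes a_i\otimes u\otimes a_{i+1}\otimes\dots\otimes a_q\otimes\theta(y).$$

By Lemma 6.1, the class $[\iota_*z]$ is therefore represented by $\sum_i\theta_{i*}(zu_i)$. The left $\mathcal E$-module generated by this class is a subquotient of $\bigoplus_{i,j}\mathcal E\xi_ju_i$. Its dimension is thus at most $2^{n+1}m\eta$.

The numbers $m$ and $n$ do not depend on $\eta$. So every cyclic submodule of the Tor module has dimension zero. By (F1), the Tor module itself has dimension zero. ∎

**Proof of Theorem B.** We first show that $A$ is flat over $\mathcal B$ on both sides. By (F1), $\operatorname{Aff}(M)$ is flat over the regular ring $\operatorname{Aff}(B_k)$, which is flat over $B_k$. Over the semihereditary ring $B_k$, submodules of flat modules are flat. Hence $A$ is flat over every $B_k$, and so over their directed union $\mathcal B$.

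The relative bar resolution of the $A$-bimodule $A$ has terms $A\otimes_{\mathcal B}Y_n\otimes_{\mathcal B}A=A^e\otimes_{\mathcal B^e}Y_n$. By flat base change, it gives a first-quadrant spectral sequence of left $\mathcal E$-modules
$$E^1_{n,q}=\operatorname{Tor}_q^{\mathcal B^e}(\mathcal E,Y_n)\ \Longrightarrow\ \operatorname{Tor}_{n+q}^{A^e}(\mathcal E,A).$$
By Lemma 6.2 and additivity of dimension, $\operatorname{Tor}_n^{A^e}(\mathcal E,A)$ has dimension zero for every $n$.

Finally, put $\mathcal U=\operatorname{Aff}(M)$. As a two-sided Ore localization, $\mathcal U$ is flat over $M$ on both sides, and $\mathcal U\otimes_M\mathcal U=\mathcal U$. By flat base change, the composite
$$\operatorname{Tor}_n^{M^e}(\mathcal E,M)\to\operatorname{Tor}_n^{A^e}(\mathcal E,A)\to\operatorname{Tor}_n^{\mathcal U^e}(\mathcal E,\mathcal U)$$
is an isomorphism. So the first map is injective, and $\beta_n^{(2)}(M)=0$. The assertion about derivations follows from (F3). ∎

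**Proof of Corollary C.** Split the algebra into its type I and type II parts. The type I part has diffuse centre, so its Betti numbers vanish by [Th, Theorem 2.2]. By Connes' theorem [Co], the type II part is $Z\bar\otimes R$ with $Z$ abelian, so Theorem B applies to it. The direct sum formula of [CS, §2] completes the proof. ∎

## 7. Proof of Proposition D

A group $G$ is *binate* if, for every finitely generated subgroup $H$, there are a homomorphism $\psi:H\to G$ and $u\in G$ with
$$u\psi(h)u^{-1}=h\psi(h)\qquad(h\in H).$$
Binate groups are acyclic [Be]. We show that $U(R^\omega)$ is binate.

Let $H\subset U(R^\omega)$ be countable. By hyperfiniteness, we can represent each $h\in H$ by unitaries $h_n\in D_n$, where $D_n\subset R$ is a matrix subfactor independent of $h$. Since $H$ is countable, there are integers $L_n\to_\omega\infty$ with
$$L_n\|g_nh_n-(gh)_n\|_2\to_\omega0\qquad(g,h\in H).$$

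Fix $n$ and put $L=L_n$. In $D_n'\cap R$, choose commuting unital copies $D^{(1)},\dots,D^{(L)}$ of $D^{(0)}=D_n$. Choose projections $p_1,\dots,p_L$ of equal trace and sum $1$ that commute with all these algebras. Write $h_n^{(j)}$ for the copy of $h_n$ in $D^{(j)}$, and define
$$\psi_n(h)=\sum_{j=1}^Lp_j\,h_n^{(1)}\cdots h_n^{(j)}.$$
We have $\|\psi_n(g)\psi_n(h)-\psi_n(gh)\|_2\le L\|g_nh_n-(gh)_n\|_2$. So $\psi=(\psi_n)$ is a homomorphism $H\to U(R^\omega)$.

For $j<L$, consider two embeddings of the matrix algebra $D_n^{\otimes(j+1)}$. The first maps into $p_{j+1}Rp_{j+1}$ and uses the copies $1,\dots,j+1$. The second maps into $p_jRp_j$ and uses the copies $0,\dots,j$. Their units have equal trace, so they are conjugate by a partial isometry in $R$.

Add these partial isometries, together with one from $p_1$ to $p_L$. The sum is a unitary $u_n$ satisfying
$$\|u_n\psi_n(h)u_n^*-h_n\psi_n(h)\|_2\le2L^{-1/2}.$$
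Thus $u=(u_n)$ satisfies $u\psi(h)u^{-1}=h\psi(h)$ for all $h\in H$. ∎
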